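\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thetafacts}[theorem]{Some facts on theta functions}
\newtheorem{lattices}[theorem]{Theta series of lattices}
\newtheorem{detreps}[theorem]{Determinantal representations}
\newtheorem{periods}[theorem]{Period coordinates}
\newtheorem{fields}[theorem]{The vector fields}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

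\begin{document}

\title{Positive product formulas for Bessel functions of type A and
theta series of hyperbolic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: Primary 33C67;
Secondary 43A62, 14H42, 60B20.}
\footnotetext{\emph{Key words and phrases}: multivariate Bessel functions,
product formulas, Weyl chambers, hypergroups, $\beta$-addition,
hyperbolic polynomials, theta series.}}

\begin{abstract}
The Bessel functions $J_k$ of type $A_{N-1}$ are conjectured to satisfy a
positive product formula for every multiplicity $k\ge0$. For $k=1/2,1,2$ such
a formula comes from the addition of Hermitian matrices over $\R,\C,\mathbb H$.

We prove the conjecture in every rank for $k=2/3$ and $k=3/4$, where no
underlying group is available. Thus the $\beta$-addition of random matrix
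theory preserves positivity for $\beta=4/3$ and $\beta=3/2$, and we obtain two
new series of self-dual commutative hypergroups on Weyl chambers. The
convolutions are explicit. They are marginals of a measure on hyperbolic plane
curves of degree $N$, whose density is built from the discriminant, a period
determinant, and the Siegel theta series of the root lattice $A_2$ or $A_1$.
\end{abstract}

\section{Introduction}

For an integer $N\ge2$ consider the Weyl chamber
$\Xi_N:=\{\lambda\in\R^N:\lambda_1\ge\ldots\ge\lambda_N\}$ of type $A$, and for
$k>0$ the Dunkl operators
$$T_i:=\partial_i+k\sum_{j\ne i}\frac{1-s_{ij}}{\lambda_i-\lambda_j}
\qquad(i=1,\ldots,N),$$
where $s_{ij}$ exchanges $\lambda_i$ and $\lambda_j$. For $\xi\in\C^N$, the
Bessel function $J_k(\cdot,\xi)$ is the unique symmetric entire function with
$J_k(0,\xi)=1$ and $p(T)J_k(\cdot,\xi)=p(\xi)J_k(\cdot,\xi)$ for all symmetric
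polynomials $p$. For $k=1/2,1,2$ these are spherical functions on the spaces of
Hermitian matrices over $\R,\C,\mathbb H$. Therefore
\begin{equation}\label{product}
J_k(\lambda,\xi)J_k(\mu,\xi)=\int_{\Xi_N}J_k(\nu,\xi)\,
d(\delta_\lambda*_k\delta_\mu)(\nu)\qquad(\xi\in\C^N),
\end{equation}
where the probability measure $\delta_\lambda*_k\delta_\mu$ is the law of the
spectrum of a sum of two independent, uniformly distributed matrices with
spectra $\lambda$ and $\mu$.

A central conjecture of Dunkl theory states that a positive product formula of
this kind exists for all root systems and all nonnegative multiplicities, and
that it defines a hypergroup on the Weyl chamber; see R\"osler \cite{R1},
\cite{R2}, and the recent survey \cite{RV}, where it is listed as open. In type
$A$ it is also known as the positivity conjecture for $\beta$-addition,
$\beta=2k$; see \cite{GM}, \cite{BCG}. It is a continuous analogue of Stanley's
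conjecture \cite{St} on the structure constants of Jack polynomials. Positivity
is known in rank one, in the group cases, for radial test functions \cite{R1},
and for $k=1$ and all finite Coxeter groups \cite{BBO}. In type $B$, R\"osler
\cite{R2} obtained continuous series of hypergroups by analytic continuation
in a dimension parameter, and Voit \cite{V2} did so for Heisenberg convolutions
and multivariate Laguerre functions. In these series, however, the multiplicity
of the roots $e_i-e_j$ is still fixed by the underlying field. To our
knowledge, no $k>0$ other than $1/2,1,2$ was known for which (\ref{product})
holds with positive measures for all $N$.

In this paper we find two such values. As the case $N=2$ is classical, we
assume $N\ge3$ throughout. The main result, proved in Section 5, is as follows.

\begin{theorem}\label{main1}
Let $N\ge3$ and $k\in\{2/3,3/4\}$. For all $\lambda,\mu\in\Xi_N$ there is a
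unique compactly supported probability measure $\delta_\lambda*_k\delta_\mu$ on
$\Xi_N$ which satisfies {\rm(\ref{product})}. Its support is the set of all
spectra of sums of two real symmetric matrices with spectra $\lambda$ and $\mu$.

Moreover, $(\Xi_N,*_k)$ is a commutative hypergroup with identity $0$,
involution $\bar\lambda=(-\lambda_N,\ldots,-\lambda_1)$, and Haar measure
$$|\Delta(\lambda)|^{2k}\,d\lambda,\qquad
\Delta(\lambda):=\prod_{i<j}(\lambda_i-\lambda_j).$$
Its characters are the functions $J_k(\cdot,i\xi)$ with $\xi\in\Xi_N$.
\end{theorem}

To describe the convolution, we replace a pair of matrices $(X,Y)$ by the form
$\det(zI-xX-yY)$. Let $\cP$ be the affine space of real forms $F(x,y,z)$ of
degree $N$ in which $z^N$ has the coefficient $1$. Let $dF$ be its Lebesgue
measure, and let $D(F)$ be the discriminant, which vanishes precisely when the
complex projective curve $\Gamma_F=\{F=0\}$ is singular. We call $F$
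\emph{strictly hyperbolic} if $F(v,\cdot)$ has $N$ real roots
$z_1(v)>\ldots>z_N(v)$ for each $v\in\R^2\setminus\{0\}$. The strictly
hyperbolic forms with $D(F)\ne0$ constitute a nonempty open set
$\cH\subset\cP$; see \cite{N}. With $F\in\cH$ we associate the three spectra
\begin{equation}\label{spectra}
\lambda:=z(1,0),\qquad\mu:=z(0,1),\qquad\nu:=z(1,1)\qquad\text{in }\Xi_N.
\end{equation}

The curve $\Gamma_F$ has genus $g=(N-1)(N-2)/2$. A \emph{marking} is a
symplectic basis $(\mathsf a_j,\mathsf b_j)$ of $H_1(\Gamma_F,\Z)$. We call it
\emph{adapted} if complex conjugation maps each $\mathsf a_j$ to
$-\mathsf a_j$. A marking determines the Riemann matrix $\tau$, the determinant
$$\Omega:=\det\Bigl(\oint_{\mathsf a_j}\frac{t^mz^n\,dt}{F_z(t,1,z)}
\Bigr)_{1\le j\le g,\ m+n\le N-3},$$
and, for each positive definite integral lattice $\Lambda$, the theta series
$$\Theta_\Lambda:=\sum_{v_1,\ldots,v_g\in\Lambda}
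\exp\Bigl(\pi i\sum_{j,l}\tau_{jl}\langle v_j,v_l\rangle\Bigr).$$
If $\Lambda$ is even, then $|\Omega|$ and $\Theta_\Lambda$ are the same for all
adapted markings, and we regard them as functions on $\cH$. This applies to
the root lattices $A_r=\{n\in\Z^{r+1}:\sum n_i=0\}$.

\begin{theorem}\label{main2}
Let $N\ge3$, and let $(k,r)=(3/4,1)$ or $(k,r)=(2/3,2)$. Then
\begin{equation}\label{mk}
dm_k:=|D|^{k-1}\,|\Omega|^{-r/2}\,\Theta_{A_r}\,dF
\end{equation}
is a positive measure on $\cH$. Up to a positive constant, its image under
$F\mapsto(\lambda,\mu,\nu)$ is
$$d(\delta_\lambda*_k\delta_\mu)(\nu)\;
|\Delta(\lambda)\Delta(\mu)|^{2k}\,d\lambda\,d\mu.$$
\end{theorem}

The proof imitates an integration by parts on pairs of matrices. There, the
vector field given by a spectral projection has the divergence
$2k\sum_{j\ne i}(\lambda_i-\lambda_j)^{-1}$. After some preparations in
Section 2, we construct in Section 3 vector fields on $\cH$ with the same
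divergence. This works for each integral lattice of rank $r$ whose roots form a
spherical $4$-design, with
\begin{equation}\label{kr}
k=(10-r)/12.
\end{equation}
In Section 4 we show for $A_1$ and $A_2$ that the singular curves produce no
boundary terms. Section 5 derives the product formula. The method reaches only
special values of $k$, and we do not settle the conjecture for general $k$.

We use Vinnikov's theory of determinantal representations \cite{Vi}, \cite{HV}.
Its connection with the spectra of sums of matrices is due to Speyer \cite{Sp}.
The one-form in Lemma \ref{disc} is known from the Bergman tau function and the
genus one free energy of matrix models \cite{KK}, \cite{EKK}, and our proof of
this lemma follows the pattern of \cite{KKZ}. Lemma \ref{residue} was suggested
by the nonsurjectivity of the Wahl map for curves on $K3$ surfaces \cite{W}.
The relevant root lattices are the simply laced members of Deligne's
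exceptional series \cite{De}. It is known from \cite{MMS} that their theta
series of genus one satisfy differential equations of second order.

\section{Hyperbolic curves and theta series}

We write $t=x/y$ and $F(t,z):=F(t,1,z)$. For $D(F)\ne0$, the function $t$ has
degree $N$ on $\Gamma=\Gamma_F$, and the holomorphic differentials are the
$h\,dt/F_z$ with polynomials $h(t,z)$ of degree at most $N-3$. The notation
$A\asymp B$ means that $A/B$ lies between positive constants which depend only
on $N$.

\begin{thetafacts}\label{facts}
We refer to \cite{F} and, for (\ref{rauch}), to \cite{KK}. Fix a marking. Let
$\omega=(\omega_1,\ldots,\omega_g)$ be the normalized holomorphic
differentials, $E(p,q)$ the prime form, and
$\theta(u)=\sum_{n\in\Z^g}e^{\pi in^T\tau n+2\pi in^Tu}$. Let $B(p,q)$ be the
symmetric bidifferential whose only pole is on the diagonal, where
$$B=\bigl((\zeta_1-\zeta_2)^{-2}+S^{(\zeta)}(\zeta_1)+O(\zeta_1-\zeta_2)\bigr)
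\,d\zeta_1\,d\zeta_2$$
in a local coordinate $\zeta$, and whose $\mathsf a$-periods vanish. Then
$\oint_{\mathsf b_j}B(\cdot,q)=2\pi i\,\omega_j(q)$. For a second coordinate
$\xi$ we have, with the Schwarzian derivative $\{\zeta,\xi\}$,
\begin{equation}\label{schwarz}
S^{(\zeta)}\cdot(d\zeta/d\xi)^2=S^{(\xi)}-\tfrac16\{\zeta,\xi\}.
\end{equation}

A \emph{theta function of second order} is an entire function $f$ on $\C^g$ with
\begin{equation}\label{second}
f(u+m+\tau n)=e^{-2\pi in^T\tau n-4\pi in^Tu}f(u)\qquad(m,n\in\Z^g).
\end{equation}
These functions are even, and they are spanned by the functions
$f_e(u):=\theta(e+u)\theta(e-u)$, $e\in\C^g$. We write $f^{(n)}$ for the $n$-th
derivative of $f$ at $0$, regarded as a symmetric multilinear form. By
Corollary 2.12 of \cite{F} and linearity,
\begin{equation}\label{fay}
W_f(p,q):=\frac{f(\int_q^p\omega)}{E(p,q)^2}
=f(0)B(p,q)+\tfrac12f^{(2)}(\omega(p),\omega(q)).
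\end{equation}
In particular, $E^{-2}$ has an expansion at the diagonal with the same two
leading terms as $B$. For $f(0)\ne0$ we put
$$G_f(p,q):=\frac{W_f(p,q)}{f(0)}\cdot\frac{(t(p)-t(q))^2}{dt(p)\,dt(q)}.$$
This function is unchanged by M\"obius transformations of $t$. On an unramified
fibre of $t$ it equals $1$ for $p=q$ and $0$ for $p\ne q$.

We call $F$ \emph{generic} if $D(F)\ne0$ and all ramification points $b$ of $t$
are simple with $t_b:=t(b)\ne\infty$. At $b$ we always use a coordinate $\zeta$
with $t=t_b+\zeta^2/2$. Differentials and $S$ are evaluated in this coordinate,
and primes denote derivatives in $\zeta$ at $b$. Notice that $z'\ne0$, as
$\Gamma$ is smooth. The $t_b$ are local coordinates on the space of branched
coverings, and Rauch's formulas state that, for fixed $t(q)$,
\begin{equation}\label{rauch}
\partial_{t_b}\tau_{jl}=2\pi i\,\omega_j(b)\omega_l(b),\qquad
\partial_{t_b}\omega(q)=\omega(b)B(b,q).
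\end{equation}
\end{thetafacts}

\begin{lattices}
Let $\Lambda$ be a positive definite integral lattice of rank $r$ whose set of
roots $R=\{\alpha\in\Lambda:|\alpha|^2=2\}$ is nonempty. We call $\Lambda$
\emph{admissible} if, for all $v\in\Lambda\otimes\R$,
\begin{equation}\label{design}
\frac1{|R|}\sum_{\alpha\in R}\langle\alpha,v\rangle^2=\frac2r|v|^2,\qquad
\frac1{|R|}\sum_{\alpha\in R}\langle\alpha,v\rangle^4=\frac{12}{r(r+2)}|v|^4.
\end{equation}
One checks directly that $A_1$, $A_2$, and $\Z^4$ are admissible. We put
\begin{equation}\label{flambda}
f_\Lambda(u):=\frac1{|R|}\sum_{\alpha\in R}\sum_{v\in\Lambda^g}
\exp\Bigl(\pi i\sum_{j,l}\tau_{jl}\langle v_j,v_l\rangle
+2\pi i\sum_ju_j\langle\alpha,v_j\rangle\Bigr).
\end{equation}
The substitution $v_j\mapsto v_j+n_j\alpha$ shows that $f_\Lambda$ satisfies
(\ref{second}), and $f_\Lambda(0)=\Theta_\Lambda$. With $\T:=\R^g/\Z^g$,
termwise integration and multiplication give
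\begin{equation}\label{examples}
f_{A_r}=\int_\T f_e\cdot\theta(e)^{r-1}\,de,\qquad
f_{\Z^4}=\theta(0)^2f_0.
\end{equation}
\end{lattices}

\begin{detreps}\label{det}
For Hermitian $N\times N$ matrices $X,Y$ let $\Phi(X,Y):=\det(zI-xX-yY)\in\cP$.
Let $F\in\cH$. We identify line bundles of degree $g-1$ on $\Gamma_F$ with
points $e\in\C^g/(\Z^g+\tau\Z^g)$ in such a way that the effective ones are
given by $\theta(e)=0$. We need the following known results.
\begin{enumerate}
\item[(1)] The line bundles $L$ for which $L\otimes\bar L$ is canonical form
finitely many real tori of dimension $g$. The suitably twisted eigenvector
bundle maps the unitary conjugacy classes in $\Phi^{-1}(F)$ bijectively onto
one of these tori, say $\T_F$, and $\theta$ has no zero on $\T_F$. The $2^g$
theta characteristics in $\T_F$ correspond to the orthogonal conjugacy classes
of real symmetric pairs. See \cite{Vi}, \cite{HV}.
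\item[(2)] The flows $\dot X=0$, $\dot Y=i[(tX+Y)^n,Y]$ with $t\in\R$,
$n\ge1$, preserve $F$. They are Hamiltonian on conjugacy classes and thus
preserve Lebesgue measure. They act on $\T_F$ by translations, and together
they act transitively. See \cite{AM}, \cite{G}.
\item[(3)] Let $(X,Y)$ correspond to $e\in\T_F$. For a real point
$p=p_i(v):=(v:z_i(v))$ of $\Gamma_F$, $v=(x,y)$, let $P(p)$ be the spectral
projection of $xX+yY$ for the eigenvalue $z_i(v)$. Then
\begin{equation}\label{szego}
\tr(P(p)P(q))=G_{f_e}(p,q).
\end{equation}
Indeed, the pairing of a left eigenvector at $q$ with a right eigenvector at
$p$, divided by $t(p)-t(q)$, has its only pole on the diagonal. It is thus the
Szeg\H o kernel $\theta(e+\int_q^p\omega)/(\theta(e)E(p,q))$. See \cite{BV}.
\end{enumerate}
\end{detreps}

For an adapted marking and $c>0$ we put
$\vartheta_c:=\sum_{n\in\Z^g}e^{-\pi c\,n^T({\rm Im}\,\tau)n}$ and
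$\vartheta:=\vartheta_1\ge1$.

\begin{lemma}\label{positive}
Let $F\in\cH$ and $r\in\{1,2\}$.
\begin{enumerate}
\item[\rm(1)] For each real symmetric pair in $\Phi^{-1}(F)$ there is an
adapted marking in which this pair corresponds to $e=0$. In this marking,
$\T_F=\T$, and $\theta>0$ on $\T$.
\item[\rm(2)] $\Theta_{A_r}>0$, and $0\le G_{f_{A_r}}(p,q)\le1$ for all real
points $p,q$.
\item[\rm(3)] In the marking of {\rm(1)}, with $\kappa$ running through all
half-integer characteristics,
$$\Theta_{A_r}\asymp\vartheta^r,\qquad
\sum_{e\in\T,\,2e=0}\theta(e)^4\asymp\vartheta^4,\qquad
\max_\kappa|\theta[\kappa](0)|\asymp\vartheta.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Conjugation reverses intersection numbers. The anti-invariant cycles thus
form a primitive Lagrangian sublattice, and adapted markings exist. In such a
marking, $2\,{\rm Re}\,\tau$ is integral, and conjugation acts on the Jacobian
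by $u\mapsto-\bar u$. Hence $\T_F=\kappa+\T$, where $\kappa=\tau a+a'$ with
$a,a'\in\{0,1/2\}^g$ is the characteristic of the given pair. The function
$\theta[\kappa]$ has no zero on $\R^g$. It is therefore even, and it is
multiplied by $(-1)^{2a_j}$ under translation by the unit vector
$\mathbf e_j$. Evaluation at $-\mathbf e_j/2$ gives $a_j=0$. After replacing
$\mathsf b_j$ by $\mathsf b_j+2a_j'\mathsf a_j$ we have $\kappa=0$.

As the bundle $\kappa$ is real, the function
$\overline{\theta(-\bar u)}=\theta(u+{\rm diag}\,{\rm Re}\,\tau)$ has the same
divisor as $\theta$. So the diagonal of ${\rm Re}\,\tau$ is integral, and
$\theta$ is real on $\T$. It has no zero there and has the mean value $1$.

(2) By (\ref{examples}), $\Theta_{A_r}=\int_\T\theta^{r+1}de>0$, and
$G_{f_{A_r}}$ is the mean of the $G_{f_e}$ with the weight $\theta(e)^{r+1}$.
Now use (\ref{szego}).

(3) By Poisson summation, a centered Gaussian sum over a coset of a lattice is
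at most the sum over the lattice. Hence $|\theta[\kappa](0)|\le\vartheta$ and
$2^{-g}\vartheta\le\vartheta_4\le\vartheta_2\le\vartheta$. Moreover,
$$0<\theta\le\vartheta\ \text{ on }\T,\qquad
\sum_{e\in\T,\,2e=0}\theta(e)=2^g\vartheta_4,\qquad
\int_\T\theta^2\,de=\vartheta_2.$$
Finally, $\vartheta_2^2\le\int_\T\theta^3de\le\vartheta^2$ by the
Cauchy--Schwarz inequality and $\int_\T\theta\,de=1$. These facts imply (3).
\end{proof}

\section{A divergence formula}

The computations in this section are local and holomorphic. We carry them out
in the complexification $\cP_\C$ of $\cP$, where $\lambda_1,\ldots,\lambda_N$
still denote the roots of $F(1,0,\cdot)$.

\begin{lemma}\label{disc}
On the set of generic $F\in\cP_\C$, and for each marking,
\begin{equation}\label{discformula}
d\log\bigl(D\,\Omega^6\Delta(\lambda)^{-3}\bigr)
=\sum_b\bigl(\tfrac12\,d\log z'(b)-6S(b)\,dt_b\bigr).
\end{equation}
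\end{lemma}

\begin{proof}
Let $\Psi$ be the difference of both sides. A change of marking multiplies
$\Omega$ by a factor $\det(c\tau+d)$ and subtracts
$2\pi i\,\omega(p)^T(c\tau+d)^{-1}c\,\omega(q)$ from $B(p,q)$. By (\ref{rauch}),
it does not change $d\log\Omega+\sum_bS(b)dt_b$. Thus $\Psi$ is a single-valued
holomorphic one-form. Outside a set of codimension two, only the following
degenerations occur. In each case we use (\ref{schwarz}) and compute modulo
one-forms with bounded coefficients.
\begin{enumerate}
\item[(1)] \emph{A simple ramification point lies over $\infty$.} Write
$1/t=s+\xi^2/2$ with a holomorphic function $s$ of $F$. This point contributes
the factor $s$ to $\Delta(\lambda)^2$. We have $t_b=1/s$,
$(d\zeta/d\xi)^2=-s^{-2}$, and $\{\zeta,\xi\}=-3/(2s)$, while $z'(b)$ is
holomorphic and nonzero. Both sides of (\ref{discformula}) have the singular
part $-\frac32d\log s$.

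\item[(2)] \emph{Two ramification points merge on a smooth curve.} Write
$t=t_0+\xi^3/3-\eps^2\xi$ with $t_0$ and $\eps^2$ holomorphic in $F$. At
$\xi=\pm\eps$ we have $t_b=t_0\mp\frac23\eps^3$,
$(d\zeta/d\xi)^2=\pm2\eps$, and $\{\zeta,\xi\}=-1/(4\eps^2)$, while $S^{(\xi)}$
and $\log(dz/d\xi)$ are holomorphic. The two terms on the right hand side have
the singular parts $-\frac12d\log\eps$ and $\frac12d\log\eps$, which cancel.

\item[(3)] \emph{The curve has one node, at a finite point and without vertical
tangent.} Near the node the curves have equations
$(z-a(t))^2=u(t)((t-t_0)^2-\eps^2)$ with a unit $u$, and $D/\eps^2$ is a unit.
We choose the vanishing cycle as an $\mathsf a$-cycle. By Chapter III of
\cite{F}, $\Omega$ then has a nonzero limit, and $B$ converges away from the
node. The neck is a cylinder $|{\rm Re}\,\xi|\le\log(c/|\eps|)$ with
$t=t_0+\eps\cosh\xi$. There,
$$B-\frac{d\xi_1\,d\xi_2}{4\sinh^2((\xi_1-\xi_2)/2)}$$
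is holomorphic and uniformly bounded, and its periods around the neck vanish in
both variables. Its Laurent expansion in $e^{\xi_1},e^{\xi_2}$ shows that it is
$O(|\eps|^2)$ on the middle circle. At the ramification points $\xi=0,\pi i$ we
therefore have $S^{(\xi)}=-\frac1{12}+O(|\eps|^2)$. Moreover, $t_b=t_0\pm\eps$,
$(d\zeta/d\xi)^2=\pm\eps$, $\{\zeta,\xi\}=1/4$, and
$z'(b)^2=\pm\eps\,u(t_b)$. Hence $S(b)=\mp1/(8\eps)+O(|\eps|)$, and the right
hand side has the singular part $(\frac12+\frac32)\,d\log\eps$. So has the left
hand side.
\end{enumerate}
By the theorems of Riemann and Hartogs, $\Psi$ extends holomorphically to
$\cP_\C$. It is invariant under $F(x,y,z)\mapsto c^NF(x,y,z/c)$, $c\in\C^*$.
This action has positive weights on all coordinates of $\cP_\C$, and so
$\Psi=0$.
\end{proof}

\begin{periods}\label{coordinates}
Fix a generic $F\in\cH$, and consider the affine subspace of $\cP_\C$ through
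$F$ on which $F(0,1,\cdot)$, i.e.\ $\mu$, is fixed. At the points
$q_1,\ldots,q_N$ over $t=\infty$ we use the coordinate $-1/t$. There
$z=\lambda_it+\gamma_i+O(1/t)$, where $\sum\gamma_i=\sum\mu_i$. We put
$I_j:=\oint_{\mathsf a_j}z\,dt/t$.

The tangent vectors of this subspace are the $\dot F=t\,h(t,z)$ with
$\deg h\le N-1$. If $\dot z$ denotes the variation of $z$ for fixed $t$, we
describe $\dot F$ by the differential
$$\eta:=\dot z\,dt/t=-h\,dt/F_z.$$
It is holomorphic outside the $q_i$, it has the principal parts
$(\dot\lambda_i+\dot\gamma_i/t)\,dt$, and its $\mathsf a$-periods are the
$\dot I_j$. Counting dimensions, we see that
$\lambda_1,\ldots,\lambda_N,\gamma_1,\ldots,\gamma_{N-1},I_1,\ldots,I_g$ are
local coordinates, and that
\begin{equation}\label{basis}
\partial_{\lambda_i}\ \text{ has }\ \eta=B(\cdot,q_i),\qquad
\partial_{I_j}\ \text{ has }\ \eta=\omega_j.
\end{equation}
The parts of degree $N$ and $N-1$ of $F(t,z)$ are $\prod_i(z-\lambda_it)$ and
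$-\sum_i\gamma_i\prod_{j\ne i}(z-\lambda_jt)$. Each of them contributes a factor
$\Delta(\lambda)$ to the Jacobian, and the Jacobian of the $I_j$ with respect
to the remaining coefficients is $\pm\Omega$. Thus, up to a constant,
\begin{equation}\label{jacobian}
dF=\Delta(\lambda)^2\,\Omega^{-1}\,d\lambda\,d\gamma\,dI.
\end{equation}

At a ramification point, $t\,\eta/d\zeta=\zeta\dot z$ and
$\dot\zeta=-\dot t_b/\zeta$. Comparison of the coefficients of $1$ and $\zeta^2$
gives
\begin{equation}\label{variation}
\dot t_b=-t_b\,\eta(b)/z',\qquad
2(z')^{\displaystyle\cdot}=t_b\,\eta''+\eta(b)+z'''\,\dot t_b.
\end{equation}
The discriminant of $F(t,\cdot)$ is $\Delta(\lambda)^2\prod_b(t-t_b)$, and its
value at $t=0$ is fixed and nonzero. Hence
$d\log\Delta(\lambda)=-\frac12\sum_bd\log t_b$. For
$\cE:=D\,\Omega^6\Delta(\lambda)^{-2}$, Lemma \ref{disc} and (\ref{variation})
now yield
\begin{equation}\label{dE}
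d\log\cE(\eta)=3\sum_b\Bigl[\frac{t_b}{z'}\Bigl(\frac{\eta''}{12}
-\frac{z'''\eta}{12z'}+2S\eta\Bigr)+\frac{\eta}{4z'}\Bigr](b).
\end{equation}
\end{periods}

The following identity is the main step of the proof.

\begin{lemma}\label{residue}
Let $f$ be a theta function of second order, $q=q_i$, and $\eta=W_f(\cdot,q)$.
Then $d\log\cE(\eta)=-3\sum_bt_bK_b/z'(b)$, where
$$K_b:=f^{(2)}(\omega(b),\omega(b))\,B(b,q)
+\tfrac16f^{(4)}(\omega(b),\omega(b),\omega(b),\omega(q)).$$
\end{lemma}

\begin{proof}
For $p_1,p_2\in\Gamma$ and $u=\int_{p_2}^{p_1}\omega$ we define
$$H(p_1,p_2):=\frac1{E(p_1,p_2)^2}\Bigl(\sum_j\partial_jf(u)\,\omega_j(q)
+2f(u)\int_{p_2}^{p_1}B(\cdot,q)\Bigr).$$
If $p_1$ runs through $\mathsf b_j$, then $f(u)$ and $E^2$ are multiplied by the
same factor. Apart from this factor, the first summand changes by
$-4\pi i\,\omega_j(q)f(u)$ according to (\ref{second}), and the second one by
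$4\pi i\,\omega_j(q)f(u)$. So $H$ is a single-valued antisymmetric
bidifferential. Its poles are at most simple and lie on $p_1=p_2$, $p_1=q$, and
$p_2=q$. Consider the meromorphic differential
$$\chi(p):=\sum_{\tilde p\ne p,\ t(\tilde p)=t(p)}
\frac{t(p)\,H(p,\tilde p)}{(z(p)-z(\tilde p))\,dt(\tilde p)}.$$
It is holomorphic over $t=\infty$, because $t(p)/(z(p)-z(\tilde p))$ is bounded
there and $1/dt$ has a double zero. Over finite $t$, the function $z$ separates
the points of each fibre. Moreover, two sheets $\tilde p$ which merge at a
point different from $p$ together give a holomorphic contribution, namely a
trace. Thus the only poles of $\chi$ are the ramification points $b$, and they
come from the term in which $p$ and $\tilde p$ have the coordinates $\zeta$ and
$-\zeta$.

For this term, Taylor expansion of $f$ and (\ref{fay}) show that the bracket in
the definition of $H$ is
$2\int_{-\zeta}^{\zeta}\eta+(2\zeta)^3K_b+O(\zeta^5)$. As
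$E^{-2}=(2\zeta)^{-2}+S+O(\zeta^2)$, we get
$$H(\zeta,-\zeta)=\frac{\eta}{\zeta}
+2\zeta\Bigl(\frac{\eta''}{12}+2S\eta+K_b\Bigr)+O(\zeta^3),$$
with all coefficients evaluated at $b$. This has to be multiplied by
$$-\frac{t_b+\zeta^2/2}{2\zeta^2\,(z'+z'''\zeta^2/6+O(\zeta^4))}.$$
Therefore
$$-\mathop{\rm Res}_b\chi=\frac{t_b}{z'}\Bigl(\frac{\eta''}{12}
-\frac{z'''\eta}{12z'}+2S\eta+K_b\Bigr)+\frac{\eta}{4z'}.$$
The residues add up to zero, and the claim follows from (\ref{dE}).
\end{proof}

\begin{fields}
Let $f$ be a theta function of second order with $f(0)\ne0$. For
$v\in\R^2\setminus\{0\}$, $1\le i\le N$, and a linear form $\ell$ on $\R^2$ we
define a tangent vector $V=V^f_{v,i,\ell}$ at $F\in\cH$ by
\begin{equation}\label{defV}
Vz_j(w)=\ell(w)\,G_f(p_j(w),p_i(v))\qquad
(w\in\R^2\setminus\{0\},\ 1\le j\le N).
\end{equation}
It is unique, as the $dz_j(w)$ span the cotangent space. To see that it exists,
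we may assume $\ell(v)=1$ by linearity, and then $v=(1,0)$ and $\ell=x$ by a
linear change of $(x,y)$. In this case (\ref{defV}) says that $V$ fixes $\mu$
and has the differential $\eta=W_f(\cdot,q_i)/f(0)$. By (\ref{fay}) and
(\ref{basis}), which does not require $F$ to be generic, this means
\begin{equation}\label{Vcoord}
f(0)V=f(0)\,\partial_{\lambda_i}
+\frac12\sum_jf^{(2)}(\mathbf e_j,\omega(q_i))\,\partial_{I_j}.
\end{equation}
For a density $\rho$ we write $\dv_\rho V:=\rho^{-1}\dv(\rho V)$.
\end{fields}

\begin{theorem}\label{divergence}
Let $\Lambda$ be an admissible lattice of rank $r$, and let $k=(10-r)/12$.
Consider an open subset of $\cH$ with a continuous adapted marking for which
$\Theta_\Lambda\ne0$. Then $\rho:=|D|^{k-1}|\Omega|^{-r/2}\Theta_\Lambda$ and the
vector fields $V=V^{f_\Lambda}_{v,i,\ell}$ satisfy
\begin{equation}\label{div}
\dv_\rho V=2k\,\ell(v)\sum_{j\ne i}\frac1{z_i(v)-z_j(v)}.
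\end{equation}
\end{theorem}

\begin{proof}
A linear change of $(x,y)$ multiplies $D$, $\Omega$, and $dF$ by constants. We
may thus assume that $v=(1,0)$ and $\ell=x$, and by continuity that $F$ is
generic. As $D$ and $i^g\Omega$ are real, we may omit the absolute values.
Since $-r/2=6k-5$, Eq.~(\ref{jacobian}) gives
\begin{equation}\label{rhocoord}
\rho\,dF=\Delta(\lambda)^{2k}\,\cE^{k-1}\,\Theta_\Lambda\,d\lambda\,d\gamma\,dI
\end{equation}
on the parallel subspaces of \ref{coordinates}, to which $V$ is tangent.

Put $f=f_\Lambda$ and $q=q_i$. For a term of (\ref{flambda}) we write
$v_b=\sum_j\omega_j(b)v_j$ and $v_q=\sum_j\omega_j(q)v_j$, and we extend the
scalar product bilinearly. By (\ref{rauch}), $\partial_{t_b}$ multiplies this
term by $\frac12(2\pi i)^2\langle v_b,v_b\rangle$. By polarization of
(\ref{design}), the means over $R$ of
$\langle\alpha,v_b\rangle\langle\alpha,v_q\rangle$ and
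$\langle\alpha,v_b\rangle^3\langle\alpha,v_q\rangle$ are
$\frac2r\langle v_b,v_q\rangle$ and
$\frac{12}{r(r+2)}\langle v_b,v_b\rangle\langle v_b,v_q\rangle$. Hence
\begin{align*}
\partial_{t_b}\Theta_\Lambda&=\frac r4\,f^{(2)}(\omega(b),\omega(b)),\\
(\partial_{t_b}f^{(2)})(\omega(b),\omega(q))
&=\frac{r+2}{12}\,f^{(4)}(\omega(b),\omega(b),\omega(b),\omega(q)).
\end{align*}
The coefficients in (\ref{Vcoord}) are functions of the $t_b$. By
(\ref{basis}), (\ref{variation}), and (\ref{rauch}), the divergence of
$\Theta_\Lambda V$ with respect to $d\lambda\,d\gamma\,dI$ therefore equals
\begin{align*}
-\sum_b\frac{t_b}{z'(b)}\Bigl(&B(b,q)\,\partial_{t_b}\Theta_\Lambda
+\tfrac12(\partial_{t_b}f^{(2)})(\omega(b),\omega(q))\\
&+\tfrac12f^{(2)}(\omega(b),\omega(b))B(b,q)\Bigr)
=-\frac{r+2}4\sum_b\frac{t_bK_b}{z'(b)}.
\end{align*}
By Lemma \ref{residue}, this is $\frac{r+2}{12}\Theta_\Lambda V\log\cE$. As
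$(r+2)/12=1-k$, it cancels the contribution of $\cE^{k-1}$ in (\ref{rhocoord}).
Thus $\dv_\rho V=\partial_{\lambda_i}\log\Delta(\lambda)^{2k}$, as claimed.
\end{proof}

\section{Integration by parts on the space of curves}

From now on let $(k,r)=(3/4,1)$ or $(2/3,2)$, and let $\rho_k>0$ be the density
in (\ref{mk}). It is unbounded near the singular curves. We control it by a
comparison with the images $\pi_\R$ and $\pi_\C$ under $\Phi$ of the Lebesgue
measures on pairs of real symmetric and of complex Hermitian matrices.

\begin{proposition}\label{compare}
The measures $\pi_\R$ and $\pi_\C$ are concentrated on $\cH$ and have densities
$$\rho_\R\asymp|D|^{-1/2}|\Omega|^{-2}\vartheta^4,\qquad\rho_\C\asymp|\Omega|.$$
In particular,
\begin{equation}\label{hoelder}
\rho_k\le C\rho_\R^{2-2k}\rho_\C^{2k-1},\qquad
m_k(A)\le C\,\pi_\R(A)^{2-2k}\,\pi_\C(A)^{2k-1}
\end{equation}
for all Borel sets $A\subset\cH$.
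\end{proposition}

\begin{proof}
In both cases $\Phi$ is a proper polynomial map whose image contains $\cH$.
Preimages of proper algebraic subsets of $\cP$ are thus null sets. We may
therefore restrict our attention to the open semialgebraic set $\cH'\subset\cH$
of common regular values, where the densities are smooth and positive.

On pairs of matrices consider the vector field
$(\dot X,\dot Y)=(\ell(1,0)P,\ell(0,1)P)$ with $P=P(p_i(v))$. By first order
perturbation theory, its divergence is the right hand side of (\ref{div}), with
$1/2$ or $1$ in place of $k$. By (\ref{szego}), its image under $d\Phi$ is
$V^{f_e}_{v,i,\ell}$.

For any fixed probability measure on $\Phi^{-1}(F)$, $F\in\cH'$, the means of
these images span the tangent space. In fact, assume that a covector
$\sum_ac_a\,dz_{i_a}(v_a)$ annihilates all these means. Then the mean of the
squared Hilbert--Schmidt norm of $\sum_ac_a\ell(v_a)P(p_{i_a}(v_a))$ vanishes for
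$\ell=x,y$. So the covector annihilates the image of $d\Phi$ at some point of
the fibre, and it is zero. Consequently, (\ref{div}) for these mean fields
determines a density up to a locally constant factor.

In the complex case, $e$ is uniformly distributed on $\T$ for given $F$ by
\ref{det}(2). The mean of
$W_{f_e}/f_e(0)=B+\sum_{j,l}\partial_j\partial_l\log\theta(e)\,\omega_j\otimes\omega_l$
is $B$. Integration over the fibres thus shows that $\rho_\C$ satisfies
(\ref{div}) with multiplicity $1$ for the fields which are given by
$\partial_{\lambda_i}$ in the coordinates of \ref{coordinates}. By
(\ref{jacobian}), so does $|\Omega|$. As $\cH'$ has finitely many components,
$\rho_\C\asymp|\Omega|$.

In the real case, the preimage of a small ball in $\cH'$ consists of $2^g$
sheets of conjugacy classes. For each sheet we take the marking of Lemma
\ref{positive}(1). By (\ref{examples}), the fields $V^{f_0}$ of the sheet are
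those of the lattice $\Z^4$. Theorem \ref{divergence} with $r=4$ shows that the
sheet contributes the density $c\,|D|^{-1/2}|\Omega|^{-2}\theta(0)^4$. The factor
$c>0$ is locally constant on the semialgebraic set $\Phi^{-1}(\cH')$, and so it
takes finitely many values. In the marking of one fixed sheet, these numbers
$\theta(0)$ become the $\theta(e)$ with $e\in\T$, $2e=0$. Lemma \ref{positive}(3)
now gives the estimate for $\rho_\R$.

Finally, $\rho_k\asymp|D|^{k-1}|\Omega|^{6k-5}\vartheta^{10-12k}$ with
$\vartheta\ge1$ and $10-12k\le8-8k$. This and H\"older's inequality imply
(\ref{hoelder}).
\end{proof}

Thus $m_k$ is finite on bounded sets and has polynomial growth. The next lemma
is needed for curves with nonreal singular points.

\begin{lemma}\label{small}
Let $M$ run through a fixed ball of matrices, and let $0<\delta<1$.
\begin{enumerate}
\item[\rm(1)] Among complex symmetric matrices, the set with $|\det M|\le\delta$
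and $|\tr\adj M|\le\sqrt\delta$ has the volume $O(\delta^{3-\eps})$ for each
$\eps>0$.
\item[\rm(2)] Among all complex matrices, the set with $|\det M|\le\delta$,
$|\tr\adj M|\le\sqrt\delta$, and $|\tr(M^*\adj M)|\le\sqrt\delta$ has the volume
$O(\delta^{3+1/(2N)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that $(|\det M|+|\tr\adj M|^2)^{-c}$ is locally
integrable for $0<c<3$. By homogeneity we only have to check this at $0$. After
a congruence we may replace $\tr\adj M$ by the sum of the antidiagonal
cofactors of $M$. Put $w_1=w_N=N$ and $w_i=0$ otherwise. Substitute
$m_{ij}\mapsto s^{(i-j)^2+w_i+w_j}m_{ij}$, and divide each of the two
polynomials by the lowest power of $s$ which occurs in it. For $s\ne0$ this does
not affect integrability. For $s=0$ the polynomials become
$$p_1=\prod_im_{ii},\qquad p_2=\pm2\prod_im_{i,i+1},$$
and $(|p_1|+|p_2|^2)^{-c}\le|p_1p_2|^{-2c/3}$ is locally integrable for $c<3$.
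By \cite{DK}, the supremum of the exponents of local integrability is lower
semicontinuous in such holomorphic families. This proves (1).

(2) By the Schur decomposition we may take $M$ upper triangular, with the weight
$|\Delta(m_{11},\ldots,m_{NN})|^2$. This weight turns into Lebesgue measure on
the coefficients of the characteristic polynomial. So the first two conditions
give $O(\delta^3)$. For a fixed diagonal, $\tr(M^*\adj M)$ is a polynomial of
degree $N$ in the other entries and their conjugates, in which
$\bar m_{1N}m_{12}m_{23}\cdots m_{N-1,N}$ has the coefficient $\pm1$. By the
Remez inequality \cite{BG}, the third condition gives a further factor
$O(\delta^{1/(2N)})$.
\end{proof}

\begin{proposition}\label{parts}
Let $U=\sum_i\varphi_iV^f_{v,i,\ell}$ with $f=f_{A_r}$, where the $\varphi_i$ are
bounded smooth real functions on $\cH$ with bounded support. If
$\dv_{\rho_k}U$ is bounded, then $\int_\cH\dv_{\rho_k}U\,dm_k=0$.
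\end{proposition}

\begin{proof}
We work in a large closed ball of $\cP$ which contains the support of $U$. By
Lemma \ref{positive}(2), the $Uz_j(w)$ are bounded uniformly for $|w|=1$. So $U$
is bounded, and the locally Lipschitz function
$$d_1(F):=\min_{|w|=1}\ \min_j\,(z_j(w)-z_{j+1}(w))$$
satisfies $|Ud_1|\le C$. Let $d_2$ be the distance from $\{F\in\cP:D(F)=0\}$, and
let $\psi$ be smooth with $\psi=0$ on $[0,1/2]$ and $\psi=1$ on $[1,\infty[$. The
field $\psi(d_1/\delta_1)\psi(d_2/\delta_2)U$ is Lipschitz with compact support in
$\cH$, and so its divergence has the integral $0$. We let first $\delta_2$ and
then $\delta_1$ tend to $0$. The proposition follows once we know that
\begin{equation}\label{tubes}
m_k(d_1\le\delta)=o(\delta),\qquad m_k(d_1\ge c,\ d_2\le\delta)=o(\delta)
\end{equation}
for $\delta\to0$ and each fixed $c>0$.

If $d_1(\Phi(X,Y))\le\delta$, then $xX+yY$ has two eigenvalues at distance
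$O(\delta)$ for one of $O(1/\delta)$ fixed unit vectors $(x,y)$. Weyl's
integration formula gives $\pi_\R(d_1\le\delta)=O(\delta)$ and
$\pi_\C(d_1\le\delta)=O(\delta^2)$. By (\ref{hoelder}),
$m_k(d_1\le\delta)=O(\delta^{2k})=o(\delta)$.

Now let $d_1(F)\ge c$ and $d_2(F)\le\delta$ with $\delta$ small. Then $F$ is
within $\delta$ of a form with a singular curve, and this form belongs to a
fixed compact set of strictly hyperbolic forms. Its singular points therefore
lie in a fixed compact subset of $(\C\setminus\R)\times\C$. We choose a
$\sqrt\delta$-net of this set with $O(\delta^{-2})$ points. At one of these points
$(t,z)$ we have $F=O(\delta)$ and $F_t,F_z=O(\sqrt\delta)$.

For such a point, $(X,Y)\mapsto M:=zI-tX-Y$ is an affine isomorphism with
uniformly bounded distortion. It maps the real symmetric pairs onto the complex
symmetric matrices and the Hermitian pairs onto all complex matrices. Moreover,
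$F=\det M$, $F_z=\tr\adj M$, and, in the Hermitian case,
$$\tr(M^*\adj M)=NF+(\bar z-z)F_z+(\bar t-t)F_t.$$
By Lemma \ref{small}, the second set in (\ref{tubes}) has the $\pi_\R$-measure
$O(\delta^{1-\eps})$ and the $\pi_\C$-measure $O(\delta^{1+1/(2N)})$. For small
$\eps$, (\ref{hoelder}) completes the proof.
\end{proof}

\section{The product formula and the hypergroup structure}

On symmetric functions, the Dunkl Laplacian $\sum_iT_i^2$ is given by
$$L=\sum_i\partial_i^2+2k\sum_{i\ne j}\frac1{\lambda_i-\lambda_j}\,\partial_i.$$
It is symmetric with respect to $|\Delta(\lambda)|^{2k}d\lambda$. We also use that
the Dunkl transform is an automorphism of the Schwartz space which turns $L$
into multiplication by $-|\xi|^2$, that it is injective on bounded measures,
and that it satisfies a Plancherel theorem; see \cite{dJ}, \cite{RV}. From now
on $\lambda,\mu,\nu$ are also regarded as the functions (\ref{spectra}) on $\cH$.

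\begin{lemma}\label{wave}
Let $h$ be a symmetric polynomial, and let $\varphi(\lambda,\mu)$ be a Schwartz
function which is symmetric in $\lambda$ and in $\mu$. Then
$$\int L_\lambda\varphi\cdot h(\nu)\,dm_k=\int\varphi\cdot(Lh)(\nu)\,dm_k
=\int L_\mu\varphi\cdot h(\nu)\,dm_k.$$
\end{lemma}

\begin{proof}
As $m_k$ has polynomial growth, we may assume that $\varphi$ has compact
support. With $f=f_{A_r}$ we consider
$$U=\sum_i\partial_{\lambda_i}\varphi\cdot h(\nu)\,V^f_{(1,0),i,x},\qquad
\tilde U=\sum_j\varphi\cdot\partial_jh(\nu)\,V^f_{(1,1),j,x}.$$
Both fields fix $\mu$. By (\ref{defV}), (\ref{div}), and the symmetry of $G_f$,
$$\dv_{\rho_k}U=L_\lambda\varphi\cdot h+A,\qquad
\dv_{\rho_k}\tilde U=\varphi\cdot Lh+A$$
with the same bounded function
$A=\sum_{i,j}G_f(p_i(1,0),p_j(1,1))\,\partial_{\lambda_i}\varphi\,\partial_jh$.
Proposition \ref{parts} yields the first equation. The second one follows by
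exchanging $x$ and $y$.
\end{proof}

\begin{proposition}\label{kernel}
There are probability measures $m_{\lambda,\mu}$ on $\Xi_N$, weakly continuous in
$(\lambda,\mu)\in\Xi_N^2$, such that the image of $m_k$ under
$F\mapsto(\lambda,\mu,\nu)$ is a positive multiple of
$dm_{\lambda,\mu}(\nu)\,|\Delta(\lambda)\Delta(\mu)|^{2k}d\lambda\,d\mu$. They have
compact support, and $\delta_\lambda*_k\delta_\mu:=m_{\lambda,\mu}$ satisfies
{\rm(\ref{product})}.
\end{proposition}

\begin{proof}
Let $h$ be a symmetric polynomial. By Lemma \ref{wave}, the tempered functional
$\varphi\mapsto\int\varphi\,h(\nu)\,dm_k$ vanishes on the range of
$(L_\lambda+L_\mu)^n$ for $2n>\deg h$. Its Dunkl transform on $\R^N\times\R^N$ is
thus supported at the origin. Hence there is a polynomial $Mh$, symmetric in
$\lambda$ and in $\mu$, with
$$\int\varphi\,h(\nu)\,dm_k=\int_{\Xi_N^2}\varphi\cdot Mh\cdot
|\Delta(\lambda)\Delta(\mu)|^{2k}\,d\lambda\,d\mu,$$
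and $L_\lambda Mh=MLh=L_\mu Mh$. The measure $m_k$ is homogeneous under dilations
of $(x,y)$. So $M1$ is a nonzero, nonnegative, homogeneous polynomial which is
annihilated by $L_\lambda+L_\mu$. Harmonic polynomials of positive degree have
weighted mean $0$ on the sphere, and so $M1$ is constant. We normalize $m_k$ by
$M1=1$. Then $M$ preserves degrees of homogeneity.

The conditional laws $m_{\lambda,\mu}$ of $\nu$ have the moments $Mh(\lambda,\mu)$
for almost all $(\lambda,\mu)$. By \ref{det}(1), they are supported by the set
$\Sigma(\lambda,\mu)$ of spectra of the matrices
${\rm diag}(\lambda)+u\,{\rm diag}(\mu)u^T$ with $u\in SO_N$. By the
Stone--Weierstrass theorem they extend to a weakly continuous family which has
these two properties for all $(\lambda,\mu)$. In particular, by the
Hoffman--Wielandt inequality,
\begin{equation}\label{propagation}
|\nu-\lambda|\le|\mu|\qquad\text{on the support of }m_{\lambda,\mu}.
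\end{equation}

We now identify $M$ by a symbol argument which goes back to Berezin. Fix $\mu$
and $n\ge0$, and let $M_nh(\lambda)$ be the coefficient of $s^n$ in
$Mh(\lambda,s\mu)$. The operator $M_n$ on symmetric polynomials commutes with $L$
and lowers degrees by $n$. By (\ref{propagation}), $M_nh(\lambda)=0$ whenever $h$
vanishes to order $n+1$ at $\lambda$. So all $(n+1)$-fold commutators of $M_n$
with multiplication operators vanish. Thus $M_n$ is a differential operator of
order at most $n$ with polynomial coefficients in the elementary symmetric
functions. In the variables $\lambda$, its coefficients are rational with poles
only on the walls $\lambda_i=\lambda_j$.

Consider any nonzero operator with these properties, of order $m\le n$ and with
principal symbol $\sigma(\lambda,\xi)$. Commutation with $L$ gives
$\langle\xi,\nabla_\lambda\rangle\sigma=0$. This excludes poles on the walls, as
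$\langle\xi,\nabla_\lambda\rangle$ would raise their order. So $\sigma$ is a
polynomial, homogeneous of degree $m-n$ in $\lambda$. Hence $m=n$, and
$\sigma=p(\xi)$ with a symmetric polynomial $p$. We apply this first to $M_n$ and
then to $M_n-p(T)$, and obtain $M_n=p(T)$ with $p$ homogeneous of degree $n$ or
zero.

Let $J^{(n)}(\cdot,\xi)$ be the homogeneous part of degree $n$ of
$J_k(\cdot,\xi)$. Then $p(T)J^{(a)}(\cdot,\xi)=p(\xi)J^{(a-n)}(\cdot,\xi)$ for
$a\ge n$. As $m_{0,\mu}=\delta_\mu$, the case $a=n$, $\lambda=0$ gives
$p(\xi)=J^{(n)}(\mu,\xi)$. Therefore
$$\int J^{(a)}(\nu,\xi)\,dm_{\lambda,\mu}(\nu)
=\sum_{n=0}^aJ^{(a-n)}(\lambda,\xi)\,J^{(n)}(\mu,\xi).$$
Summation over $a$ yields (\ref{product}).
\end{proof}

The measure in (\ref{product}) is unique by the injectivity of the Dunkl
transform. So the product formula and Theorem \ref{main2} are proved. For the
hypergroup axioms we need the exact supports.

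\begin{lemma}\label{support}
The support of $m_{\lambda,\mu}$ is $\Sigma(\lambda,\mu)$ for all
$\lambda,\mu\in\Xi_N$.
\end{lemma}

\begin{proof}
A change of marking permutes the $n=4^g$ functions
$\theta[\kappa](0)^8\Omega^{-4}$. Their power sums $s_1,\ldots,s_n$ are thus
holomorphic on $\{F\in\cP_\C:D(F)\ne0\}$. They stay bounded at curves with one
node, as one sees in the marking from case (3) in the proof of Lemma
\ref{disc}, and they are homogeneous under the action of $\C^*$ used there. So
they are polynomials. By Lemma \ref{positive}(3), the polynomial
$Q:=\sum_j|s_j|^{2n!/j}$ is comparable on $\cH$ with a positive power of
$\vartheta^2/|\Omega|$. As $r<4$, Proposition \ref{compare} gives
$$\rho_k/\rho_\R\asymp|D|^{k-1/2}(\vartheta^2/|\Omega|)^{(r-4)/2}
\asymp|D|^{k-1/2}Q^{-a}\qquad\text{for some }a>0.$$

For almost all $(\lambda,\mu)$, the conditional law of $F$ under $m_k$ is
therefore the image of a probability measure $\psi(u)\,du$ on $SO_N$ under
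$u\mapsto\Phi({\rm diag}(\lambda),u\,{\rm diag}(\mu)u^T)$, where
$$\psi\asymp c(\lambda,\mu)\,|\tilde D|^{k-1/2}\tilde Q^{-a}.$$
Here $\tilde D$ and $\tilde Q$ are the pullbacks of $D$ and $Q$, normalized to
have maximal modulus $1$. They are polynomials of bounded degree on the
connected group $SO_N$. By compactness, the Haar measures of the sets
$\{|\tilde D|\le\eps\}$ and $\{\tilde Q\le\eps\}$ tend to $0$ with $\eps$,
uniformly in $(\lambda,\mu)$.

The marginal densities of $(\lambda,\mu)$ under $m_k,\pi_\R,\pi_\C$ are constant
multiples of the powers $2k,1,2$ of $|\Delta(\lambda)\Delta(\mu)|$. As
$2k=(2-2k)+2(2k-1)$, the estimate (\ref{hoelder}) also holds for the
conditional laws, with a uniform constant. For some fixed $\eps$, the set
$\{\tilde Q>\eps\}$ thus has $\psi$-mass at least $1/2$. This bounds
$c(\lambda,\mu)$ from below, and so $\psi\ge c_0|\tilde D|^{k-1/2}$ with a uniform
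$c_0>0$. Hence the $\psi$-mass of each nonempty open subset of $SO_N$ has a
positive lower bound independent of $(\lambda,\mu)$.

Now let $(\lambda,\mu)$ be arbitrary, and let $K$ be a closed ball around a point
of $\Sigma(\lambda,\mu)$. We have shown that $m_{\lambda',\mu'}(K)$ has a positive
lower bound for almost all $(\lambda',\mu')$ near $(\lambda,\mu)$. Weak continuity
gives $m_{\lambda,\mu}(K)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Only the statements on the hypergroup remain. The weakly continuous convolution
$*_k$ extends bilinearly to bounded measures. By (\ref{product}), the identity
$J_k(\bar\lambda,\xi)=J_k(\lambda,-\xi)$, and the injectivity of the Dunkl
transform, it is commutative, associative, and compatible with the involution,
and $\delta_0$ is its identity. By Lemma \ref{support}, its supports are those of
the orbit hypergroup of $O_N$ acting on the real symmetric matrices. Hence the
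axioms of \cite{J} on supports hold as well.

For a symmetric Schwartz function $\varphi$ with Dunkl transform $\hat\varphi$,
the function $\mu\mapsto(\delta_\lambda*_k\delta_\mu)(\varphi)$ has the transform
$J_k(\lambda,i\xi)\hat\varphi(\xi)$. Evaluation at $\xi=0$ shows that
$|\Delta(\mu)|^{2k}d\mu$ is a Haar measure. By (\ref{propagation}), the hypergroup
has polynomial growth. By \cite{V1}, all its characters thus belong to the
support of the Plancherel measure. By the Plancherel theorem and the
Riemann--Lebesgue lemma for the Dunkl transform, this support consists of the
$J_k(\cdot,i\xi)$ with $\xi\in\Xi_N$.
\end{proof}

\begin{remark}
The root lattices $D_4,E_6,E_7,E_8$ are admissible as well, and (\ref{kr}) leads
to the following list:
$$\begin{array}{c|cccccc}
\Lambda&A_1&A_2&D_4&E_6&E_7&E_8\\\hline
k&3/4&2/3&1/2&1/3&1/4&1/6
\end{array}$$
The lattice $D_4$ gives the multiplicity of the real symmetric matrices. Theorem
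\ref{divergence} holds in all six cases, but the boundary estimates of Section 4
use $k>1/2$. We expect that Theorems \ref{main1} and \ref{main2} remain true for
$k=1/3,1/4,1/6$ with the theta series of $E_6,E_7,E_8$. We have not proved this.
\end{remark}

\end{document}
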